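# Idempotents and Homomorphisms of Fourier-Stieltjes Algebras of Groupoids

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove the idempotent theorem for groupoids. If $G$ is a second countable locally compact groupoid with a Haar system, or a measured groupoid, then every integer valued element of the Fourier-Stieltjes algebra $\mathcal B(G)$ of norm less than $M$ is a signed sum of at most $\exp(160M^4)$ indicator functions of cosets. The same bound holds for every locally compact group, abelian or not. We then determine all point maps that induce homomorphisms from the Fourier-Stieltjes algebra of a countable measured equivalence relation into that of a discrete measured groupoid. Neither amenability nor complete boundedness is assumed. It follows that, for properly infinite ergodic equivalence relations, the abstract algebra $\mathcal B(R)$ is a complete invariant of $R$ up to mutual virtual embedding.

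## Introduction

The results below belong to two subjects, the homomorphism theory of group algebras and the duality theory of groupoids. We recall each of them before stating our theorems.

In 1960 P. J. Cohen [C1] proved that the idempotents in the Fourier-Stieltjes algebra of a locally compact abelian group are the indicator functions of the sets in the coset ring. He deduced that homomorphisms between these algebras come from piecewise affine maps [C2]. B. Host [Ho] extended the idempotent theorem to all locally compact groups, and M. Ilie and N. Spronk [I-S] extended the homomorphism theorem to completely bounded homomorphisms, for amenable groups. B. Green and T. Sanders [G-S] showed for abelian groups that the number of cosets is bounded in terms of the norm $M$. Sanders obtained the bound $\exp(M^{4+o(1)})$ for finite abelian groups [S2], and better exponents are known in some abelian cases. For non-abelian groups the published bounds known to us are iterated exponentials; see [S1].

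M. E. Walter [W] proved that $B(G)$, with its norm, determines the group $G$. In search of a similar duality for groupoids, A. Ramsay and Walter [R-W] introduced the algebra $\mathcal B(G)$ of a locally compact groupoid, and J. Renault [Re] introduced its counterpart for a measured groupoid. A. Paterson [P] proved a duality theorem for a continuous version. The problem of what these algebras remember is raised again in [B-K-M-S].

For groupoids even the idempotents present a difficulty. If $G=\mathbb N\times\mathbb N$, then $\mathcal B(G)$ is the algebra of Schur multipliers, and the description of its idempotents is a problem of A. Katavolos and V. Paulsen [K-P]. After progress by M. Goh and H. Hatami [G-H], a solution was announced in [B-G-H-J-N]. The results for groups and for matrices do not combine to give one for groupoids, because a decomposition of a matrix need not respect its symmetries (Example 6.3).

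Call a subset $C$ of a groupoid a *coset* if $CC^{-1}C\subseteq C$. Our first main result is:

(I) An integer valued element of $\mathcal B(G)$ of norm less than $M$ is a sum of at most $\exp(160M^4)$ functions $\pm1_C$, where the $C$ are Borel cosets. Hence the idempotents of $\mathcal B(G)$ are exactly the indicator functions of the sets in the coset ring.

The other two concern a countable measured equivalence relation $R$.

(II) A nonsingular map $\varphi$ from part of a discrete measured groupoid $H$ into $R$ carries $\mathcal B(R)$ into $\mathcal B(H)$ iff its domain splits into finitely many members of the coset ring, on each of which each coordinate of $\varphi(\gamma)$ depends only on $r(\gamma)$ or only on $s(\gamma)$.

(III) Every algebra isomorphism of $\mathcal B(R)$ onto $\mathcal B(S)$ comes from such a map. If $R$ and $S$ are ergodic and non-atomic, each of them then embeds virtually in the other. If neither has a finite invariant measure, the converse holds.

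Several ideas in the proof of (I) are borrowed. Induction through almost integer valued functions is due to Green and Sanders. The sets we call stable are the good sets of M. Malliaris and S. Shelah [M-S]. Goh and Hatami found such sets by a tree argument and averaged over them to lower a Hilbert space norm. The further point needed here is that the pieces of the decomposition come from a family defined without any choices, so that a groupoid permutes them. We do not use [B-G-H-J-N], whose argument may overlap with our Section 2, and we claim no priority for matrices. For tensor algebras, which correspond to full equivalence relations, questions like (II) go back to S. Saeki [Sa].

Two problems are not settled here. We do not know the best exponent in (I), which lies between 1 and 4. Also, (II) does not describe the homomorphisms defined on the algebra of a groupoid with isotropy.

Section 1 contains background. Section 2 proves a lemma on Hilbert spaces and applies it to groups. Sections 3, 4 and 5 prove (I), (II) and (III), and Section 6 contains counter-examples.

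## 1. Background on Groupoids

Let $G$ be a groupoid with unit space $X$, range and source maps $r$ and $s$, and left Haar system $\lambda$. The measure $\lambda^x$ lives on $xG=r^{-1}(x)$. For a measure $\mu$ on $X$ put $\lambda^\mu=\int\lambda^x\,d\mu(x)$. Then $\mu$ is *quasiinvariant* if inversion preserves the null sets of $\lambda^\mu$.

We treat two settings together.

(a) In the setting of [R-W], $G$ is second countable, locally compact and Hausdorff. A set is null if it is null for every quasiinvariant $\mu$ (or every $\lambda^\mu$).

(b) In the setting of [Re], $G$ is a standard Borel groupoid and one quasiinvariant $\mu$ is fixed. We may pass to the restriction of $G$ to a conull set of units.

In both settings, a Borel set $N\subseteq X$ is null iff $\lambda^x(s^{-1}N)=0$ for almost every $x$.

A *representation* $\pi$ is a Borel action of $G$ by unitary operators on a Borel bundle $\mathcal K$ of separable Hilbert spaces. Bounded Borel sections $\xi,\eta$ have the *coefficient*
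$$[\pi,\xi,\eta](\gamma)=(\pi(\gamma)\xi(s(\gamma))\mid\eta(r(\gamma))).$$
The algebra $\mathcal B(G)$ consists of the coefficients, modulo null sets, with pointwise operations. We use the norm of [Re],
$$\|b\|=\inf\{\|\xi\|_\infty\|\eta\|_\infty:b=[\pi,\xi,\eta]\}.$$
Direct sums and tensor products show that $\mathcal B(G)$ is a Banach algebra in this norm. A multiplier norm is used in [R-W], but the functions are the same. If $f$ is bounded and Borel on $X$, then $f\circ r$ and $f\circ s$ have norm at most $\sup|f|$. The algebra is stable under composition with inversion.

Let $T_2$ be the full equivalence relation on $\{1,2\}$. We need the following fact ([R-W, Theorems 3.5 and 5.3], [Re]).

(F) A function is a coefficient with $\|\xi\|_\infty\|\eta\|_\infty\le M$ iff it is the $(1,2)$ corner of a positive definite Borel function on $G\times T_2$ bounded by $M$.

The *coset ring* of $G$ is the Boolean algebra generated by the Borel cosets, modulo null sets.

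**Lemma 1.1.** If $C$ is a Borel coset, then $1_C\in\mathcal B(G)$ and $\|1_C\|\le1$.

**Proof.** Put $\Omega_x=\{(\gamma,\gamma')\in xG\times xG:\gamma^{-1}\gamma'\in C\}$. Since $C$ is a coset, two rows of $\Omega_x$ are equal or disjoint. Thus $\Omega_x$ is a union of rectangles with disjoint first sides and disjoint second sides. Let $I_x$ be the countable set of those rectangles whose sides both have positive measure. By Fubini's Theorem they cover almost all of $\Omega_x$. The groupoid acts on the sets $I_x$ by left translation.

Let $a_i(x)$ be the member of $I_x$ whose $i$-th side contains $x$, if there is one. Put $p(\gamma,(i,j))=1$ if $\gamma a_j(s(\gamma))=a_i(r(\gamma))$, and put $p=0$ otherwise. As a diagonal coefficient of a permutation action, $p$ is positive definite.

Its $(1,2)$ corner is $1_{C_0}$, where $C_0$ is the Borel set of those $\gamma\in C$ for which the row and the column through $(r(\gamma),\gamma)$ have positive measure. The $(2,1)$ corner is $1_{C_0^{-1}}$. The diagonal corners are Borel too, since they record whether two rows, or two columns, defined by $C_0$ meet in a set of positive measure. So (F) applies.

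Finally, the covering of $\Omega_x$ shows that $\lambda^{s(\gamma)}(C\setminus C_0)=0$ for $\lambda^x$-almost every $\gamma$. Hence $C\setminus C_0$ is null. ∎

The standard results of descriptive set theory used below are in [Ke].

## 2. Almost Integral Vectors

Fix a real Hilbert space $\mathcal H$, a subset $U$ of its closed unit ball, a subspace $W$ over $\mathbb Q$, and a number $M\ge1$. Put
$$J=\lceil8M^2\rceil,\qquad\rho_j=M^2-j/8,\qquad\epsilon_j=3^{j-J}/8\qquad(0\le j\le J).$$

**Definition 2.1.** A function $c:U\to\mathbb Z$ is a *pattern of level $j$* if $c=0$ or if there is a $w\in W$ with
$$\|w\|^2\le\rho_j\quad\text{and}\quad|(w\mid u)-c(u)|\le\epsilon_j\ \text{ for all }u\in U.$$
We then say that $w$ *represents* $c$. For $j<J$, an *atom of level $j$* is a pattern of level $j$ that is not the sum of two patterns of level $j+1$. An *atom* is an atom of some level.

Every pattern is bounded by $2M$. No choices enter the definition, so an isometry that carries one triple $(\mathcal H,U,W)$ onto another carries atoms to atoms.

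**Lemma 2.2.** (a) Every pattern of level $0$ is a sum of at most $2^J$ atoms.

(b) For each $u_0\in U$, at most $D=J\exp(150M^4)$ atoms are non-zero at $u_0$.

**Proof.** Since $\rho_J\le0$, the only pattern of level $J$ is $0$. Repeated splitting gives (a).

For (b), fix $j<J$, so that $\epsilon_j\le1/24$. Let $S$ be a finite set of atoms of level $j$ that are non-zero at $u_0$, and let $w_c$ represent $c\in S$. Put $\delta=\epsilon_0/(4M)$. Call a non-empty set $S'\subseteq S$ *stable* if for every $u$ there is an integer $m(u)$ such that $c(u)=m(u)$ for all but at most $\delta|S'|$ members $c$ of $S'$. We show that stable sets are singletons, and then that this forces $S$ to be small.

**Step 1. A stable set has only one element.**

Suppose that $S'$ is stable and $|S'|\ge2$. Let $w\in W$ be the mean of the $w_c$ over $S'$, and let $\sigma^2$ be the mean of $\|w_c-w\|^2$. Then
$$\|w\|^2+\sigma^2\le\rho_j.\tag{1}$$
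Each $m(u)$ is a value of some $c\in S'$, so $|c(u)-m(u)|\le4M$. Therefore
$$|(w\mid u)-m(u)|\le\epsilon_j+4M\delta\le2\epsilon_j\quad\text{for all }u.\tag{2}$$
Since $m(u_0)\ne0$, this gives $\|w\|\ge11/12$.

Distinct patterns differ by at least 1 at some point of $U$. Hence $\|w_c-w_{c'}\|\ge11/12$ for $c\ne c'$, and
$$\sigma^2=\frac1{2|S'|^2}\sum_{c,c'}\|w_c-w_{c'}\|^2\ge\frac14\Bigl(\frac{11}{12}\Bigr)^2.$$
Both terms in (1) thus exceed $1/8$, so both are at most $\rho_{j+1}$.

By (2), $w$ represents $m$ at level $j+1$. Some $c\in S'$ has $\|w_c-w\|^2\le\sigma^2$, and $w_c-w$ represents $c-m$ with error at most $3\epsilon_j=\epsilon_{j+1}$. So $c=m+(c-m)$ is not an atom of level $j$, a contradiction.

**Step 2. Counting.**

Let $S'\subseteq S$ have at least two elements, and take a $u$ at which stability fails. More than $\delta|S'|/2$ of the values $c(u)$ lie strictly on one side of a median value. Hence there is a $t\in\mathbb Z+\frac12$ such that each of the sets $\{c\in S':c(u)>t\}$ and $\{c\in S':c(u)<t\}$ has at least $\delta|S'|/2$ elements.

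Suppose that $|S|\ge(2/\delta)^d$. Splitting in this way $d$ times gives a full binary tree with non-empty leaves. Choose a path by independent uniform signs $\tau_1,\dots,\tau_d$, and choose $c$ in its leaf. The data $u_i,t_i$ of the $i$-th split depend only on $\tau_1,\dots,\tau_{i-1}$, and
$$\tau_i\bigl((w_c\mid u_i)-t_i\bigr)\ge\tfrac12-\epsilon_j\ge\tfrac13.$$
We have $\mathbb E(\tau_it_i)=0$ and $\mathbb E\|\sum\tau_iu_i\|^2\le d$. Consequently
$$d/3\le\mathbb E\Bigl(w_c\Bigm|\sum\tau_iu_i\Bigr)\le M\sqrt d,$$
so $d\le9M^2$. It follows that $|S|<(2/\delta)^{10M^2}$. Since $2/\delta=64M\,3^J\le\exp(15M^2)$, we get $|S|<\exp(150M^4)$. Summing over the levels proves (b). ∎

For later use, $J\le9M^2$ gives
$$4M\,2^JD\le\exp(160M^4).\tag{3}$$

The case of groups needs no measure theory, and it shows the idea of the next section.

**Corollary 2.3.** Let $G$ be any locally compact group, and let $b\in B(G)$ be integer valued, with $\|b\|<M$ and $M\ge1$. Then $b$ is a sum of at most $\exp(160M^4)$ functions $\pm1_C$, where each $C$ is a coset of an open subgroup. If $G$ is discrete and $b$ has finite support, the subgroups can be taken to be finite.

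**Proof.** Write $b(g)=(\pi(g)\xi\mid\eta)$ with $\|\xi\|\le M$ and $\|\eta\|\le1$, and use the real part of the inner product. Let $U=\pi(G)\eta$, and let $W$ be the rational span of $\pi(G)\xi$. The group permutes the atoms by $(ga)(u)=a(\pi(g)^{-1}u)$.

The function $u\mapsto(\xi\mid u)$ is a pattern of level 0. Write it as a sum of atoms $a_i$, and let $a'_l$ run through the atoms that are non-zero at $\eta$. Then
$$b(g)=\sum_i(ga_i)(\eta)=\sum_{i,l}a'_l(\eta)\,1_{\{g:\,ga_i=a'_l\}}(g).$$
Each set here is empty or a coset of the stabilizer of $a_i$. If $w$ represents $a_i$, that stabilizer contains $\{g:\|\pi(g)w-w\|<1/2\}$, so it is open. The count follows from (3).

If $b$ has finite support, so does $g\mapsto a_i(\pi(g)\eta)$, by the choice of $W$. This function is not zero, so its stabilizer is finite. ∎

In particular, a non-empty finite subset $E$ of any torsion free group satisfies
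$$\|1_E\|\ge\bigl(\tfrac1{160}\log|E|\bigr)^{1/4}.\tag{4}$$

## 3. The Idempotent Theorem

We now apply Lemma 2.2 in every fiber of a representation. The atoms form an invariant family. Their enumeration need not be invariant, only Borel.

**Theorem 3.1.** Let $G$ be as in either setting of Section 1. Let $b\in\mathcal B(G)$ be integer valued almost everywhere, with $\|b\|<M$ and $M\ge1$. Then there are Borel cosets $C_1,\dots,C_L$, with $L\le\exp(160M^4)$, such that
$$b=\pm1_{C_1}\pm\dots\pm1_{C_L}\quad\text{almost everywhere.}$$

**Proof.** Take $b=[\pi,\xi,\eta]$ with $\|\xi\|_\infty\le M$ and $\|\eta\|_\infty\le1$. We regard the fibers $\mathcal K(x)$ as real Hilbert spaces.

**Step 1. The sets $U_x$ and $V_x$.**

Let $U_x\subseteq\mathcal K(x)$ be the closed support of the image of $\lambda^x$ under $\gamma\mapsto\pi(\gamma)\eta(s(\gamma))$. Define $V_x$ in the same way from $\xi$. By left invariance of $\lambda$,
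$$\pi(\gamma)U_{s(\gamma)}=U_{r(\gamma)},\qquad\pi(\gamma)V_{s(\gamma)}=V_{r(\gamma)}.$$
Embed the bundle in $X\times\ell^2$. The set of $x$ for which $U_x$ meets a given open set is Borel, because the condition says that a certain set has positive $\lambda^x$-measure. The theorem of Kuratowski and Ryll-Nardzewski therefore gives Borel sections $u_k$ whose values are dense in each $U_x$. Likewise we get sections $v_k$ for $V_x$.

Let $N$ be the null set of those $x$ for which $b$ is not integer valued $\lambda^x$-almost everywhere. The set $X_0=\{x:\lambda^x(s^{-1}N)=0\}$ is Borel, invariant and conull. For $x\in X_0$, the number $b(\gamma_2^{-1}\gamma_1)$ is an integer for $\lambda^x\times\lambda^x$-almost every pair. By continuity,
$$(v\mid u)\in\mathbb Z\qquad(v\in V_x,\ u\in U_x).\tag{5}$$

Let $X_1=\{x\in X_0:\xi(x)\in V_x,\ \eta(x)\in U_x\}$. For $\lambda^x$-almost every $\gamma$ we have $\pi(\gamma)\eta(s(\gamma))\in U_x$, that is, $\eta(s(\gamma))\in U_{s(\gamma)}$. The same holds for $\xi$. Hence the Borel set $X_1$ is conull.

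**Step 2. A countable invariant supply of vectors.**

For $x\in X_0$, let $P_x$ be the projection onto the closed real span of $U_x$. By (5), distinct points of $P_xV_x$ are at distance at least 1. So $P_xV_x=\{P_xv_k(x):k\ge1\}$. Let $W_x$ be the rational span of this set. The family $(W_x)$ is invariant, and it is enumerated by Borel sections $w_n$.

Define patterns and atoms at $x$ from $(\mathcal K(x),U_x,W_x)$. An element $\gamma$ carries the atoms at $s(\gamma)$ onto the atoms at $r(\gamma)$, by $(\gamma a)(u)=a(\pi(\gamma)^{-1}u)$.

**Step 3. Borel choices.**

Patterns are continuous on $U_x$, so they are determined by their values at the points $u_k(x)$. Each of the following statements about $x$ therefore involves only countable quantifiers, and defines a Borel set:

- $w_n(x)$ represents a pattern of level $j$;
- the patterns represented by given vectors $w_n(x)$ satisfy a given linear relation;
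- $w_n(x)$ represents an atom.

For $x\in X_1$, the function $u\mapsto(\xi(x)\mid u)$ is a pattern of level 0, represented by $P_x\xi(x)\in W_x$. Use Lemma 2.2, always taking the first admissible tuple of indices. We obtain atoms $a_i(x)$, $i\le2^J$, whose sum is this pattern. We also obtain a list without repetition $a'_l(x)$, $l\le D$, of the atoms that are non-zero at $\eta(x)$. Each $a_i$ and each $a'_l$ is defined on a Borel subset of $X_1$ and is represented there by a Borel section. The integer $n_l(x)=a'_l(x)(\eta(x))$ is a Borel function of $x$, bounded by $2M$.

**Step 4. The cosets.**

Put
$$C_{il}=\{\gamma:\gamma\,a_i(s(\gamma))=a'_l(r(\gamma))\}.$$
This set is Borel, since the equation can be tested at the points $u_k(r(\gamma))$. It is a coset, since the atoms are permuted by an action of $G$.

Suppose that $\gamma$ has source $x\in X_1$ and range $y\in X_1$. Then $\pi(\gamma)^{-1}\eta(y)\in U_x$, and
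$$b(\gamma)=(\xi(x)\mid\pi(\gamma)^{-1}\eta(y))=\sum_i(\gamma a_i(x))(\eta(y))=\sum_{i,l}n_l(y)\,1_{C_{il}}(\gamma).$$
Write
$$n_l=\sum_{1\le t\le2M}\bigl(1_{\{n_l\ge t\}}-1_{\{n_l\le-t\}}\bigr).$$
The intersection of a coset with a set $r^{-1}(A)$ is again a coset. So we have at most $4M\,2^JD$ terms, and (3) finishes the proof. ∎

Together with Lemma 1.1, this gives the characterization we wanted.

**Theorem 3.2.** The idempotents of $\mathcal B(G)$ are exactly the indicator functions of the members of the coset ring.

## 4. Homomorphisms

From now on the groupoids are *discrete measured groupoids*. The fibers are countable, the Haar system consists of counting measures, and a quasiinvariant probability measure is fixed. Every conull set of units then contains an invariant conull set, so representations can be taken to be defined everywhere.

Let $H$ be such a groupoid on $(Y,\nu)$, and let $R\subseteq X\times X$ be a countable measured equivalence relation. Let $E\subseteq H$ be Borel. Let $\varphi:E\to R$ be Borel and *nonsingular*, meaning that preimages of null sets are null. We write $\varphi^*b$ for $b\circ\varphi$, extended by zero.

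We say that $\varphi$ is *elementary* on a set if there are Borel maps $\alpha,\beta:Y\to X$ for which $\varphi(\gamma)$ is given there, almost everywhere, by one of the formulas
$$(\alpha(r\gamma),\beta(s\gamma)),\quad(\alpha(s\gamma),\beta(r\gamma)),\quad(\alpha(r\gamma),\beta(r\gamma)),\quad(\alpha(s\gamma),\beta(s\gamma)).$$
The first two are the analogs of affine and anti-affine maps. The last two factor through the unit space.

We first study a single coordinate of $\varphi$. For this we use U. Haagerup's form of the non-commutative Grothendieck inequality [Ha]. It says that a bounded bilinear form $V$ on a product of two $C^*$-algebras satisfies
$$\Bigl|\sum V(a_k,b_k)\Bigr|\le\|V\|\,N(a)\,N(b),\qquad N(a)^2=\Bigl\|\sum a_k^*a_k\Bigr\|+\Bigl\|\sum a_ka_k^*\Bigr\|.\tag{6}$$

**Lemma 4.1.** Let $Z$ be a standard Borel space and let $\psi:E\to Z$ be Borel. Suppose that $\psi^*f\in\mathcal B(H)$ and $\|\psi^*f\|\le K\sup|f|$ for every bounded Borel function $f$ on $Z$. Then there are at most $256K^2$ Borel maps $\alpha_i:Y\to Z$ such that, for almost every $\gamma\in E$, the point $\psi(\gamma)$ is one of the points $\alpha_i(r\gamma)$ or $\alpha_i(s\gamma)$.

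**Proof.** We may assume that $E$ is not null. In the first two steps $Z$ is finite, and $E_k=\psi^{-1}(k)$.

**Step 1. An estimate for measures on $E$.**

Let $m$ be a probability measure on $E$ that vanishes on null sets. Let $m_r^k$ and $m_s^k$ be the images of $m|E_k$ under $r$ and $s$, and let $m_r$ and $m_s$ be their sums over $k$. Put
$$h=\max_k\frac{dm_r^k}{d\nu},\qquad h'=\max_k\frac{dm_s^k}{d\nu},\qquad\theta=\int(h+h')\,d\nu.$$
We claim that $\theta\ge1/(64K^2)$.

The probability measure $\nu'=\frac14(\nu+m_r+m_s+\theta^{-1}(h+h')\nu)$ is equivalent to $\nu$. It satisfies $m_r,m_s\le4\nu'$ and $m_r^k,m_s^k\le4\theta\nu'$. For a representation $(\pi,\mathcal K)$ of $H$, define $T_k^\pi$ on $L^2(\nu';\mathcal K)$ by
$$(T_k^\pi\zeta\mid\zeta')=\int_{E_k}(\pi(\gamma)\zeta(s\gamma)\mid\zeta'(r\gamma))\,dm(\gamma).$$
The Cauchy-Schwarz inequality gives
$$\Bigl|\sum_k(T_k^\pi\zeta_k\mid\zeta')\Bigr|\le4\sqrt\theta\,\Bigl(\sum\|\zeta_k\|^2\Bigr)^{1/2}\|\zeta'\|,$$
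and the same estimate holds for the adjoints. Let $T_k$ be the direct sum of the $T_k^\pi$ over a set of representations containing one of each equivalence class. Then $N(T)^2\le32\theta$. Let $\mathcal A$ be the $C^*$-algebra generated by the $T_k$.

For $b=[\pi,\xi,\eta]$, define a functional on $\mathcal A$ by $\ell_b(T)=(T^\pi\xi\mid\eta)$. We check that it depends only on $b$. By taking direct sums it suffices to treat $b=0$. The vectors $\pi(\gamma)\xi(s\gamma)$ span an invariant subbundle, which contains $\xi$ and is orthogonal to $\eta$ almost everywhere. The sections of this subbundle reduce every $T_k^\pi$, so $\ell_b=0$.

Thus $b\mapsto\ell_b$ is linear and contractive. Apply (6) on $\mathcal A\times\ell^\infty(Z)$ to $V(T,f)=\ell_{\psi^*f}(T)$. We get
$$1=\sum_km(E_k)=\sum_kV(T_k,1_{\{k\}})\le K\sqrt{32\theta}\,\sqrt2,$$
which is the claim.

**Step 2. Weights.**

Consider the families $p=(p_k)$ of non-negative functions in $L^\infty(Y)$ with $\sum p_k\le1$. They form a weak\* compact convex set. Put
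$$\tilde p(\gamma)=p_{\psi(\gamma)}(r\gamma)+p_{\psi(\gamma)}(s\gamma),\qquad\kappa=1/(128K^2).$$
Given $m$, let $p(y)$ place mass $1/2$ at an index attaining $h(y)$, and mass $1/2$ at an index attaining $h'(y)$. Then $\int\tilde p\,dm\ge\theta/2\ge\kappa$.

The functions in $L^\infty(E,\mathbb R)$ that are dominated by some $\tilde p$ form a weak\* closed convex set. A normal functional separating the constant $\kappa$ from this set would be a positive multiple of some $m$, and we have just excluded that. So there is one $p$ with $\tilde p\ge\kappa$ almost everywhere.

**Step 3. General $Z$.**

Embed $Z$ in $\{0,1\}^{\mathbb N}$, and apply Step 2 to the first $n$ coordinates of $\psi$. Pass to a subsequence along which the total weight of each cylinder converges weak\* in $L^\infty(Y)$. The limits define a Borel family of measures $p_y$ of mass at most 1. For every cylinder $O$,
$$p_{r\gamma}(O)+p_{s\gamma}(O)\ge\kappa\quad\text{for almost every }\gamma\in\psi^{-1}(O).$$
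Shrinking $O$ to a point, we see that $\psi(\gamma)$ has mass at least $\kappa/2$ for $p_{r\gamma}$ or for $p_{s\gamma}$. Each $p_y$ has at most $256K^2$ points of that mass. The Lusin-Novikov Theorem lists those lying in $Z$ by Borel maps. ∎

**Theorem 4.2.** The map $\varphi^*$ carries $\mathcal B(R)$ into $\mathcal B(H)$ iff $E$ is a finite disjoint union of members of the coset ring on each of which $\varphi$ is elementary.

**Proof.** Suppose that $\varphi^*\mathcal B(R)\subseteq\mathcal B(H)$. By the Closed Graph Theorem, $\varphi^*$ is bounded, say by $K$. Since $\mathcal B(R)$ contains all bounded Borel functions of either coordinate, Lemma 4.1 applies to each coordinate $\psi$ of $\varphi$. So $E$ is covered by finitely many sets of the form
$$F=\{\gamma\in E:\psi(\gamma)=\alpha(r\gamma)\},$$
or of the same form with $s$ in place of $r$.

We show that $1_F\in\mathcal B(H)$. Take an increasing sequence of finite Borel partitions of $X$ that separates points. Let $f$ assign independent random signs to the cells of the $n$-th partition, and put
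$$b_n=\mathbb E\bigl[(\psi^*f)\,(f\circ\alpha\circ r)\bigr].$$
Then $\|b_n\|\le K$. Also, $b_n$ is the indicator function of the set of $\gamma\in E$ for which $\psi(\gamma)$ and $\alpha(r\gamma)$ lie in the same cell. So $b_n\to1_F$ pointwise. The positive definite functions on $H\times T_2$ bounded by $K+1$ form a weak\* compact subset of $L^\infty$. Hence (F) gives $1_F\in\mathcal B(H)$.

By Theorem 3.2, each such $F$ is in the coset ring. Intersecting the covers for the two coordinates and making the sets disjoint gives the required partition.

For the converse, Lemma 1.1 allows us to treat one piece at a time. For the last two elementary formulas, $b\circ\varphi$ is a bounded function of $r\gamma$ or of $s\gamma$. The second formula reduces to the first by inversion.

For the first formula, let $b=[\pi,\xi,\eta]$, $\zeta_1=\eta$ and $\zeta_2=\xi$. The kernel on $X\times\{1,2\}$ defined by
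$$k((x,i),(x',j))=\begin{cases}(\pi(x,x')\zeta_j(x')\mid\zeta_i(x))&\text{if }(x,x')\in R,\\0&\text{otherwise,}\end{cases}$$
is positive definite, since it is so on each class. With $\alpha_1=\alpha$ and $\alpha_2=\beta$, the function
$$(\gamma,(i,j))\mapsto k((\alpha_i(r\gamma),i),(\alpha_j(s\gamma),j))$$
is therefore positive definite on $H\times T_2$. Its $(1,2)$ corner is in $\mathcal B(H)$ by (F), and it agrees with $b\circ\varphi$ on the piece. ∎

## 5. $\mathcal B(R)$ as an Abstract Algebra

Walter's theorem concerns isometric isomorphisms. In this section nothing is assumed about norms.

**Lemma 5.1.** Let $G$ and $H$ be discrete measured groupoids. Every isomorphism of complex algebras $\Phi:\mathcal B(G)\to\mathcal B(H)$ has the form $\varphi^*$, where $\varphi:H\to G$ is a Borel bijection modulo null sets that is nonsingular in both directions.

**Proof.** A Borel set $C$ on which $r$ and $s$ are one-one is a coset, and $1_C\mathcal B(G)=L^\infty(C)$. Countably many such sets cover $G$. So the idempotents of $\mathcal B(G)$ are order dense in the measure algebra of $G$, and likewise for $H$.

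The Boolean isomorphism induced by $\Phi$ on the idempotents thus extends to their completions, which are the measure algebras. The extension is induced by a point map $\varphi$. On each $L^\infty(C)$, the homomorphisms $\Phi$ and $\varphi^*$ are contractive for the supremum norms and agree on simple functions. Hence they agree there, and it follows that $\Phi=\varphi^*$. ∎

Let $R$ on $X$ and $S$ on $Y$ be countable measured equivalence relations. We say that $S$ *embeds virtually* in $R$ if there are a non-null Borel set $A\subseteq Y$, a Borel subrelation $S'$ of finite index in $S|A$, and a nonsingular Borel injection $A\to X$ that carries $S'$ into $R$. Finite index means that each class of $S|A$ contains only finitely many classes of $S'$.

**Theorem 5.2.** Let $R$ and $S$ be ergodic, on non-atomic measure spaces.

(a) If $\mathcal B(R)$ and $\mathcal B(S)$ are isomorphic as algebras, then each of $R$ and $S$ embeds virtually in the other.

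(b) If neither relation has a finite invariant measure in its measure class, the converse holds.

**Proof of (a).** By Lemma 5.1 the isomorphism comes from a map $\varphi:S\to R$. Apply Theorem 4.2 to $\varphi$ and to $\varphi^{-1}$, and discard an invariant null set. We obtain a Borel partition $E_1,\dots,E_n$ of $S$ such that $\varphi$ is elementary on $E_i$ and $\varphi^{-1}$ is elementary on $\varphi(E_i)$. Put $B_i=s(E_i)$.

For $(y,y')\in E_i$, the point $y'$ is a function of one coordinate $z$ of $\varphi(y,y')$. Call the other coordinate $z^*$. In each of the three possible cases we define a subrelation $S_i$ of $S|B_i$.

1. Suppose that $z$ is a function of $y$. Then $y'$ is a function of $y$. Let $f_i$ be the identity on $B_i$, and let $S_i$ be equality.
2. Suppose that $z$ and $z^*$ are both functions of $y'$. Since $\varphi$ is one-one, $y=f_i(y')$ for a Borel map $f_i$. Let the classes of $S_i$ be the fibers of $f_i$.
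3. Suppose that $z=\beta(y')$ and $z^*=\alpha(y)$. Then $\beta$ is one-one and nonsingular on $B_i$. Let $S_i$ consist of the pairs in $S|B_i$ that $\beta$ carries into $R$.

In every case, each row $\{y':(y,y')\in E_i\}$ lies in one class of $S_i$. Thus each orbit of $S$ is covered by at most $n$ classes of the relations $S_i$.

We now argue as in B. H. Neumann's covering lemma [N]. An orbit has only finitely many minimal covers by at most $n$ such classes. Indeed, enumerate the orbit. A minimal cover can be listed by repeatedly choosing one of its members that contains the first uncovered point, and each point lies in at most $n$ classes.

Let $A_i$ be the set of points of $B_i$ whose $S_i$-class occurs in one of these minimal covers. The $A_i$ are Borel and cover $Y$, so some $A_i$ is not null. It meets each orbit in finitely many classes of $S_i$.

In cases 1 and 2, $f_i(A_i)$ would be a non-null Borel set meeting every orbit in a finite set. That is impossible for an ergodic relation on a non-atomic space. So case 3 holds, and $\beta|A_i$ is a virtual embedding. By symmetry, $R$ also embeds virtually in $S$.

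**Proof of (b).** Let $I=\mathbb N\times\mathbb N$. We use the standard fact that an ergodic relation without a finite invariant measure is isomorphic to the product of $I$ with its restriction to any non-null set. After taking products with $I$, we may therefore assume that $S'$ has finite index in all of $S$, and that $\iota:Y\to X$ carries $S'$ into $R$. Discarding a null set, we may also assume that $\iota$ is nonsingular in both directions.

The index is a constant $n$, by ergodicity. Choose Borel maps $\theta_1,\dots,\theta_n$ whose values at $y$ represent the classes of $S'$ in the orbit of $y$. Choose Borel maps $t_l:Y\to\mathbb N$ such that each $(\theta_l,t_l)$ is one-one. The cosets $C_l=\{(y,y'):(\theta_l(y),y')\in S'\}$ partition $S$. On $C_l$, put
$$\varphi(y,y')=\bigl((\iota\theta_l(y),t_l(y)),\ (\iota(y'),l)\bigr)\in R\times I.$$
The map $\varphi$ is one-one, and each $\varphi(C_l)$ is a coset. Both $\varphi$ and its inverse are nonsingular and are elementary on these cosets. Since $R\times I\cong R$, Theorem 4.2 gives
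$$\mathcal B(R)\cong\mathcal B(S)\times\mathcal D$$
for some algebra $\mathcal D$.

Next split $\mathbb N$ into two infinite sets, and split $S\times I$ according to the $\mathbb N$-coordinate of the range. Each half is a coset that maps onto $S\times I$ by an elementary bijection with elementary inverse. Hence $\mathcal B(S)\cong\mathcal B(S)\times\mathcal B(S)$. As in Pełczyński's decomposition method,
$$\mathcal B(R)\cong\mathcal B(S)\times\mathcal B(S)\times\mathcal D\cong\mathcal B(S)\times\mathcal B(R).$$
By symmetry, $\mathcal B(S)$ is isomorphic to the same algebra. ∎

## 6. Counter-examples

**Example 6.1.** The bound in Theorem 3.1 cannot be less than exponential. In $\mathbb Z$, the function $1_{\{1,\dots,N\}}$ has norm $O(\log N)$. In any expression of it by cosets, the infinite cosets contribute a periodic function of finite support, which must be zero. So at least $N$ singletons occur.

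**Example 6.2.** Borel cosets are needed even for continuous idempotents. Let $G$ be the bundle of groups over the circle with fiber $\mathbb Z/7$ and monodromy $k\mapsto2k$. Its components correspond to $\{0\}$, $\{1,2,4\}$ and $\{3,5,6\}$. The indicator function of the second component is a coefficient of the regular representation with continuous sections. However, the only non-empty clopen cosets are the unit space and $G$. So that component is not in the Boolean algebra they generate.

**Example 6.3.** A decomposition of the matrix of a function need not yield a decomposition of the function. Let $E$ be the basis of a free group $F$ of countably infinite rank. The matrix $1_E(g^{-1}h)$ is supported on the edges of a tree. Sort the edges according to which end is nearer to the identity. This writes the matrix as the sum of the indicator functions of two cosets of the groupoid $F\times F$. Yet $1_E\notin B(F)$, since its restrictions to finitely generated free factors would violate (4).

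**Example 6.4.** Virtual embedding cannot be replaced by isomorphism in Theorem 5.2. Let $R$ be ergodic of type $\mathrm{III}_t$, with $0<t<1$. Choose a measure whose modular function takes values in $t^{\mathbb Z}$ and has ergodic kernel. The pairs at which the modular function lies in $t^{2\mathbb Z}$ form an ergodic subrelation $S$ of index 2 and type $\mathrm{III}_{t^2}$. Then $R$ and $S$ are not isomorphic, but $\mathcal B(R)\cong\mathcal B(S)$.

## References

[B-G-H-J-N] C. Beke, M. K. Goh, H. Hatami, S. Jaffe and D. Naylor, A characterization of idempotent Schur multipliers, preprint (2026).

[B-K-M-S] A. Buss, B. Kwaśniewski, A. McKee and A. Skalski, Fourier-Stieltjes category for twisted groupoid actions, arXiv:2405.15653.

[C1] P. J. Cohen, On a conjecture of Littlewood and idempotent measures, *Amer. J. Math.* **82** (1960), 191–212.

[C2] P. J. Cohen, On homomorphisms of group algebras, *Amer. J. Math.* **82** (1960), 213–226.

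[G-H] M. K. Goh and H. Hatami, Block complexity and idempotent Schur multipliers, preprint (2025).

[G-S] B. Green and T. Sanders, A quantitative version of the idempotent theorem in harmonic analysis, *Ann. of Math.* **168** (2008), 1025–1054.

[Ha] U. Haagerup, The Grothendieck inequality for bilinear forms on $C^*$-algebras, *Adv. Math.* **56** (1985), 93–116.

[Ho] B. Host, Le théorème des idempotents dans $B(G)$, *Bull. Soc. Math. France* **114** (1986), 215–223.

[I-S] M. Ilie and N. Spronk, Completely bounded homomorphisms of the Fourier algebras, *J. Funct. Anal.* **225** (2005), 480–499.

[K-P] A. Katavolos and V. I. Paulsen, On the ranges of bimodule projections, *Canad. Math. Bull.* **48** (2005), 97–111.

[Ke] A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[M-S] M. Malliaris and S. Shelah, Regularity lemmas for stable graphs, *Trans. Amer. Math. Soc.* **366** (2014), 1551–1585.

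[N] B. H. Neumann, Groups covered by permutable subsets, *J. London Math. Soc.* **29** (1954), 236–248.

[P] A. L. T. Paterson, The Fourier algebra for locally compact groupoids, *Canad. J. Math.* **56** (2004), 1259–1289.

[R-W] A. Ramsay and M. E. Walter, Fourier-Stieltjes algebras of locally compact groupoids, *J. Funct. Anal.* **148** (1997), 314–367.

[Re] J. Renault, The Fourier algebra of a measured groupoid and its multipliers, *J. Funct. Anal.* **145** (1997), 455–490.

[Sa] S. Saeki, Homomorphisms of tensor algebras, *Tôhoku Math. J.* **23** (1971).

[S1] T. Sanders, A quantitative version of the non-abelian idempotent theorem, *Geom. Funct. Anal.* **21** (2011), 141–221.

[S2] T. Sanders, Bounds in Cohen's idempotent theorem, *J. Fourier Anal. Appl.* **26** (2020).

[W] M. E. Walter, $W^*$-algebras and nonabelian harmonic analysis, *J. Funct. Anal.* **11** (1972), 17–38.
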